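\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\fd{{\mathfrak d}}
\def\fp{{\mathfrak p}}
\def\fA{{\mathfrak A}}
\def\Nm{{\mathrm N}}
\def\vol{\operatorname{vol}}
\def\eps{\varepsilon}
\def\mand{\qquad\mbox{and}\qquad}

\title{On the Divisor Problem for Binary Quartic Forms\\ and Incomplete Norm Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain an asymptotic formula, with both main terms, for the sum of the
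divisor function over the values of any irreducible norm form of degree $2m$
in $m\ge2$ variables. For variables of size $X$ the error term is
$O(X^m(\log X)^{-1/(50m)})$. In particular, we find the second main term for
every irreducible binary quartic form. In the theorem of Daniel this term is
hidden by the error $O(X^2\log\log X)$.

The difficulty comes from the divisors of size $X^m$, which lie exactly at the
limit of the level of distribution. We also count these divisors
asymptotically, and so obtain the expected number of integer solutions of
$yz=F(x_1,\ldots,x_m)$ with $y$ of size $X^m$.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

For $m\ge2$, we denote by $\cF_m$ the set of forms $F\in\Z[x_1,\ldots,x_m]$ of
degree $n=2m$ that meet three requirements:
\begin{itemize}
\item {\it Irreducibility:\/} $F$ is irreducible in $\Z[x_1,\ldots,x_m]$.
\item {\it Decomposability:\/} $F$ is a product of linear forms with complex
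coefficients.
\item {\it Anisotropy:\/} $F(v)\ne0$ for every nonzero $v\in\Z^m$.
\end{itemize}
The basic examples are:
\begin{itemize}
\item {\it Binary quartic forms.\/} Every irreducible one belongs to $\cF_2$.
\item {\it Incomplete norm forms\/}
$\Nm_{\Q(\vartheta)/\Q}(x_1+x_2\vartheta+\cdots+x_m\vartheta^{m-1})$, where
$\vartheta$ is an algebraic integer of degree $2m$.
\end{itemize}

We study the average of the divisor function $\tau$ over the values of such a
form. When the variables are of size $X$, there are about $X^m$ values and
they are of size $X^{2m}$. The hyperbola method thus asks for their
distribution to moduli up to $X^m$. At the top of this range each modulus
divides only boundedly many values on average, and lattice point counting
gives an error as large as the main term.

For binary cubic forms this difficulty does not arise, and Greaves~\cite{Gre}
obtained both main terms with a power saving. For $F\in\cF_2$,
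Daniel~\cite{Dan} used the geometry of numbers to find the leading term, of
order $X^2\log X$, with the error $O(X^2\log\log X)$. This error is a bound for
the contribution of the divisors close to $X^2$, and it exceeds the expected
second term. Recently, Leung and Pandey~\cite{LePa} have obtained a power
saving for the form $x_1^4+x_2^4$, using a delta method and automorphic forms.
For incomplete norm forms in more variables, a level of distribution
$X^{m-\eps}$ appears in the work of Maynard~\cite{May}.

When the divisors are weighted by a nonprincipal real character, the critical
ones cancel. This was shown by de la Bret\`eche and Tenenbaum~\cite{BT1,BT2},
and it is the basis of their work on Ch\^atelet surfaces. Without a character
the critical divisors contribute a main term. Here we evaluate it for every
$F\in\cF_m$ and every $m\ge2$.

\subsection{Notation}

The constants implied by `$O$', `$\ll$' and `$\gg$' may depend on $F$, on the
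region $\cR$, on an arbitrarily small $\eps>0$, and on any other object that
we call fixed. The letter $p$ is reserved for primes, and $n=2m$ always
denotes the degree of $F$. We put
$$
\eta=\frac1{4n}.
$$
We write $|v|$ for the maximum norm, and sums over $v$ run over $\Z^m$. For an
arithmetic function $G$ we put $G(-k)=G(k)$. The number of distinct prime
factors of $k$ is $\omega(k)$, and $k^\sharp$ is the largest squarefull
divisor of $k$. Finally,
$$
\varrho(d)=d^{-m}\,\#\{v\in(\Z/d\Z)^m~:~F(v)\equiv0\pmod d\}.
$$

\subsection{Main Results}

It follows from Lemma~\ref{lem:dens} below that there are constants $A>0$ and
$B$ with
$$
\sum_{d=1}^\infty\frac{\varrho(d)}{d^s}=\frac As+B+O(s)\qquad(s\to0^+).
$$

\begin{theorem}
\label{thm:tau}
Let $F\in\cF_m$ and let $\cR\subset\R^m$ be a bounded semialgebraic set. Then,
for $X\ge3$,
$$
\sum_{\substack{v\in X\cR\\ v\ne0}}\tau(F(v))
=c_1X^m\log X+c_0X^m+O\left(\frac{X^m}{(\log X)^{1/(50m)}}\right),
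$$
where
$$
c_1=2mA\vol\cR\mand c_0=2B\vol\cR+A\int_\cR\log|F(x)|\,dx.
$$
\end{theorem}

For instance, if $F$ is a positive definite irreducible binary quartic form
and $V$ is the area of the region $F\le1$, then
$$
\sum_{0<F(v)\le N}\tau(F(v))=V N^{1/2}\left(A\log N+2B-2A\right)
+O\left(\frac{N^{1/2}}{(\log N)^{1/100}}\right).
$$
For $x_1^4+x_2^4$ the error term of~\cite{LePa} is stronger. For a general
quartic form, and for $m\ge3$, we know of no earlier formula with an error
$o(X^m)$.

Our second result concerns the critical divisors alone. Here the leading term
itself is at stake.

\begin{theorem}
\label{thm:box}
Let $F$ and $\cR$ be as in Theorem~\ref{thm:tau}, and fix $0<\alpha<\beta$.
The number of integer solutions of
$$
yz=F(v),\qquad v\in X\cR\setminus\{0\},\qquad \alpha X^m<y\le\beta X^m,
$$
is
$$
\left(A\log(\beta/\alpha)\vol\cR+o(1)\right)X^m
$$
as $X\to\infty$.
\end{theorem}

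To prove these results, we compare the critical divisors of $F(v)$ with
slightly smaller ones, which can be counted. The difference is a sum over the
divisors with a weight of mean zero. Such a sum has mean square
$O((\log X)^\eps)$, so any sufficiently sparse set of $v$ may be ignored. For
the other $v$, the integer $F(v)$ has not many more than $\log\log X$ prime
factors. Hence, in any factorisation of it, one factor has abnormally few. As
{\it both\/} factors are close to the level of distribution, we can show that
this is rare.

The mean square estimate is an Archimedean analogue of the theorem
of~\cite{BT1}, and we prove it by the differential inequality method of Hall
and Tenenbaum~\cite[Chapter~7]{HT}. Splitting according to the number of prime
factors is the multiplication table argument of Erd\H os~\cite{Erd}. Its
combination with the Cauchy--Schwarz inequality goes back to Hooley~\cite{Hoo1}
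and is also used in~\cite{BT2}.

\section{Preparations}

\subsection{Ideals and local densities}

Since $F$ is irreducible and decomposable, it is a rational multiple of the
norm of a linear form $\theta(x)=\theta_1x_1+\cdots+\theta_mx_m$. Here the
$\theta_i$ lie in the ring of integers $\cO$ of a number field $K$ of degree
$n$. Let $\fd=(\theta_1,\ldots,\theta_m)$. By Gauss's lemma,
$F=\pm\Nm(\theta)/\Nm\fd$. Thus, for $v\ne0$, the ideal
$$
\fA(v)=\theta(v)\fd^{-1}
$$
is integral and has norm $|F(v)|$. To a nonzero integral ideal $\fa$ we attach
the lattice
$$
\Lambda_\fa=\{v\in\Z^m~:~\theta(v)\in\fa\fd\}.
$$
Its nonzero elements are the $v$ with $\fa\mid\fA(v)$.

We call an ideal $\fb$ {\it simple\/} if its prime factors are unramified, have
degree one, and lie above distinct rational primes. In this case
$\cO/\fb\cong\Z/\Nm\fb\,\Z$, so the $\theta_i$ generate $\fd/\fb\fd$ as a group.
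Therefore
\begin{equation}
\label{eq:det}
\det\Lambda_\fb=\Nm\fb\qquad(\fb\ \text{simple}).
\end{equation}
Let $\nu(k)$ be the number of simple ideals of norm $k$. This is a
multiplicative function, with $\nu(p^j)=\nu(p)\le n$ for $j\ge1$.

Put $F_1=\partial F/\partial x_1$. We say that $p$ is {\it singular for $v$\/}
if it divides both $F(v)$ and $F_1(v)$. We claim that
\begin{equation}
\label{eq:simple}
\text{if $p$ is not singular for $v$, then the $p$-part of $\fA(v)$ is simple.}
\end{equation}
Indeed, divide $\theta$ by an element that generates $\fd$ at every prime above
$p$, and compute the norm modulo $p$ as a determinant on $\cO/p\cO$. This shows
that $F(v_1+t,v_2,\ldots,v_m)$ is divisible modulo $p$ by $t^j$, where $j$ is
the sum of $e_\fp f_\fp$ over the primes $\fp$ above $p$ that divide $\fA(v)$.
Here $e_\fp$ is the ramification index and $f_\fp$ is the residue degree. If
$p$ is not singular for $v$, then $j\le1$, and~\eqref{eq:simple} follows.

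Let $\sigma(v)$ be the largest divisor of $F(v)$ composed of primes singular
for $v$. The condition $a\mid\sigma(v)$ depends only on $v$ modulo $a$, and we
denote its density by $\varrho^*(a)$. Both $\varrho$ and $\varrho^*$ are
multiplicative.

\begin{lemma}
\label{lem:dens}
For any fixed $C\ge0$, we have
\begin{itemize}
\item[(i)] $\varrho(p)=\nu(p)/p+O(p^{-2})$, and
$\varrho(p^j)\ll\min\{p^{-2},p^{-j/n}\}$ for $j\ge2$;
\item[(ii)]
$$
\sum_{a\ge1}\tau(a)^C\varrho^*(a)a^\eta<\infty\mand
\sum_{a\ \mathrm{squarefull}}\tau(a)^C\varrho(a)<\infty;
$$
\item[(iii)] with some constants $c'$ and $c>0$, for $u\ge0$,
$$
\sum_{\log p\le u}\varrho(p)\log p=u+c'+O\bigl(e^{-c\sqrt u}\bigr);
$$
\item[(iv)] with some constants $A>0$ and $B$, for all $y>0$,
$$
\sum_{d\le y}\varrho(d)=A\log y+B+O(y^{-\eta}).
$$
\end{itemize}
\end{lemma}

\begin{proof}
As a polynomial in $x_1$, the form $F$ has degree $n$ and leading coefficient
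$F(1,0,\ldots,0)\ne0$. The resultant $R(x_2,\ldots,x_m)$ of $F$ and $F_1$ is a
nonzero polynomial, because $F$ is irreducible. Any prime singular for $v$
divides $R(v_2,\ldots,v_m)$. Hence $\varrho^*(p)\ll p^{-2}$. Together
with~\eqref{eq:det} and~\eqref{eq:simple}, this gives
$\varrho(p^j)=\nu(p)p^{-j}+O(p^{-2})$ for $j\ge1$.

Next, fix $v_2,\ldots,v_m$. If $p^j\mid F(v)$, then $v_1$ is at $p$-adic
distance $O(p^{-j/n})$ from one of the $n$ roots of $F(t,v_2,\ldots,v_m)$. So
$\varrho(p^j)\ll p^{-j/n}$, and~(i) follows. We also get
$\varrho^*(p^j)\ll\min\{p^{-2},p^{-j/n}\}$ for $j\ge1$. Since
\begin{equation}
\label{eq:local}
\sum_{j\ge1}(j+1)^C\min\{p^{-2},p^{-j/n}\}\,p^{j\eta}\ll p^{-3/2},
\end{equation}
we obtain~(ii). Part~(iii) follows from~(i) and the prime ideal theorem.

By~(i) and~\eqref{eq:local}, we have
$\sum_d\varrho(d)d^{-s}=\zeta_K(1+s)J(s)$, where the Dirichlet series $J(s)$
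converges absolutely at $s=-\eta$ and $J(0)>0$. The number of ideals of norm at
most $y$ is $\kappa y+O(y^{1-1/n})$ with $\kappa>0$. Therefore
$$
\sum_{\Nm\fa\le y}\frac1{\Nm\fa}=\kappa\log y+\kappa'+O(y^{-\eta})
$$
for all $y>0$, the case $y<1$ being trivial. Convolution with the coefficients
of $J$ gives~(iv).
\end{proof}

The same count of ideals gives, by partial summation,
\begin{equation}
\label{eq:zeta}
\zeta_K(1+s+it)\ll|t|^{-1}+\log(2+|t|)\qquad(0<s\le1,\ t\ne0).
\end{equation}

\subsection{Upper bounds for sums over the values of $F$}

We need a bound of Nair--Tenenbaum type. It is a special case of a theorem of
Chan, Koymans, Pagano and Sofos~\cite[Theorem~1.9]{CKPS}.

\begin{lemma}
\label{lem:NT}
Let $G\ge0$ be a fixed arithmetic function such that, for some $C$, we have
$G(ab)\le\tau(a)^CG(b)$ whenever $\gcd(a,b)=1$. Then, for $Y\ge1$,
$$
\sum_{0<|v|\le Y}G(F(v))\ll\frac{Y^m}{\log 2Y}\sum_{k\le(2Y)^m}G(k)\varrho(k).
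$$
\end{lemma}

The hypotheses of~\cite{CKPS} on the density $\varrho$ hold by
Lemma~\ref{lem:dens}~(i) and~(iii). The required positive level of distribution
holds because, for $d\le Y$, the number of $0<|v|\le Y$ with $d\mid F(v)$ is
$\varrho(d)(2Y)^m+O(dY^{m-1})$.

From now on $X$ is sufficiently large.

\begin{lemma}
\label{lem:sing}
There is a constant $C_0\ge2/\eta$ such that, with $Z=(\log X)^{C_0}$,
$$
\sum_{\substack{0<|v|\le X\\ \sigma(v)>Z}}\tau(F(v))^{2n+1}\ll\frac{X^m}{\log X}.
$$
\end{lemma}

\begin{proof}
We first count the $v$ in the sum. There are $O(X^{m-1})$ of them with
$R(v_2,\ldots,v_m)=0$. For any other choice of $v_2,\ldots,v_m$, only
$O(\log X)$ primes can be singular, and each such prime $p>Z$ divides $F(v)$
for $O(X/Z)$ values of $v_1$. If every prime singular for $v$ is at most $Z$,
then $\sigma(v)$ has a divisor in $(Z,Z^2]$. By Lemma~\ref{lem:dens}~(ii), the
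number of such $v$ is
$$
\ll X^m\sum_{Z<a\le Z^2}\varrho^*(a)\ll X^mZ^{-\eta}.
$$
So the sum has $O(X^mZ^{-\eta}\log X)$ terms. By Lemma~\ref{lem:NT}, the mean
value of $\tau(F(v))^{4n+2}$ is at most a fixed power of $\log X$. We apply the
Cauchy--Schwarz inequality and take $C_0$ large.
\end{proof}

We keep this value of $Z$ for the rest of the paper.

\subsection{Localised sums over divisors}

\begin{lemma}
\label{lem:moment}
Fix an even integer $q\ge6$ and a Lipschitz function $w:\R\to\R$ with
$|w(\xi)|+|w'(\xi)|\ll e^{-|\xi|/2}$ almost everywhere. Put
$$
f_k(\xi)=\sum_{d\mid k}w(\xi-\log d).
$$
Suppose that $r=1$, or that $r=2$ and $\int_\R w=0$. Then, for $0<s\le1$,
$$
S(s):=\sum_{k\ge1}\frac{\mu^2(k)\varrho(k)}{k^s}\,\|f_k\|_q^r\ll s^{-\gamma},
\qquad\text{where}\quad\gamma=3^{r/q}.
$$
\end{lemma}

\begin{proof}
We may assume that $s\le s_0$, where $s_0$ is a small constant. Put
$$
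\phi_k(u)=\int_\R\bigl(f_k(\xi)+f_k(\xi-u)\bigr)^q\,d\xi.
$$
This function is even and nonnegative, and $|\phi_k|+|\phi_k'|\ll\tau(k)^q$. If
$p\nmid k$, then $\|f_{kp}\|_q^q=\phi_k(\log p)$. Writing the logarithm of a
squarefree integer as a sum over its prime factors, we get
\begin{equation}
\label{eq:deriv}
-S'(s)\le\sum_{k\ge1}\frac{\mu^2(k)\varrho(k)}{k^s}
\sum_p\frac{\varrho(p)\log p}{p^s}\,\phi_k(\log p)^{r/q}.
\end{equation}
We estimate the inner sum. For this we omit the index $k$, and write
$\tau=\tau(k)$ and $M_j=\|f\|_j^j$.

Let $U=s^{-1/2}$. Since $\phi\le2^qM_q$, the primes with $\log p\le U$
contribute $O(s^{-1/2}M_q^{r/q})$. For a bounded Lipschitz function $\psi$,
Lemma~\ref{lem:dens}~(iii) and partial summation give
$$
\sum_{\log p>U}\frac{\varrho(p)\log p}{p^s}\,\psi(\log p)
=\int_U^\infty\psi(u)e^{-su}\,du
+O\left(s^{4q}(\|\psi\|_\infty+\|\psi'\|_\infty)\right).
$$
For $\psi=1$ the right hand side is at most $1/s$. We also take $\psi=\phi$ and
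use H\"older's inequality. It follows that the primes with $\log p>U$
contribute at most
\begin{equation}
\label{eq:large p}
\frac1s\left(I+O(s^{4q}\tau^q)\right)^{r/q},
\end{equation}
where
$$
I=\int_\R\phi(u)g(u)\,du\mand g(u)=\frac s2e^{-s|u|}.
$$
By the binomial theorem,
$$
I=2M_q+\sum_{j=1}^{q-1}\binom qjI_j,\qquad
I_j=I_{q-j}=\int_\R f^{q-j}\cdot(f^j*g).
$$
Another application of H\"older's inequality gives
\begin{equation}
\label{eq:interp}
M_j\le M_r^{(q-j)/(q-r)}M_q^{(j-r)/(q-r)}\qquad(r\le j\le q).
\end{equation}
For $r\le j\le q-r$, we deduce from~\eqref{eq:interp} and Young's inequality for
products that
$$
|I_j|\le sM_jM_{q-j}\le sM_r^{q/(q-r)}M_q^{1-r/(q-r)}
\le2^{-q}M_q+O\left(s^{q/r-1}M_r^{q/r}\right).
$$

When $r=2$, the terms $I_1=I_{q-1}$ remain. In this case $w$ has an integrable
antiderivative $W$, and so $|w*g|=|W*g'|\ll s^2$. Hence
$$
|I_1|\ll s^2\tau M_{q-1}\le s^2\tau M_2^{1/(q-2)}M_q^{1-1/(q-2)}.
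$$
This gives $|I_1|\le2^{-q}M_q+O((s^2\tau)^{q-2}M_2)$, and we note that
$$
(s^2\tau)^{q-2}M_2\le s^{q/2-1}(M_2+s^2\tau^2)^{q/2}.
$$

Put $Q_1=\tau$ and $Q_2=M_2+s^2\tau^2$. Since $M_1\ll\tau$, in both cases we
have
\begin{equation}
\label{eq:I}
I+O(s^{4q}\tau^q)\le3M_q+O\left(s^{q/r-1}Q_r^{q/r}\right).
\end{equation}
We claim that
\begin{equation}
\label{eq:Q}
\sum_{k\ge1}\frac{\mu^2(k)\varrho(k)}{k^s}\,Q_r(k)\ll s^{-2}.
\end{equation}
The sums with $\tau$ and $\tau^2$ in place of $Q_r$ are Euler products, of size
$O(s^{-2})$ and $O(s^{-4})$ respectively. By Plancherel's formula,
$$
M_2=\frac1{2\pi}\int_\R|\widehat w(t)|^2
\prod_{p\mid k}\bigl(2+2\cos(t\log p)\bigr)\,dt.
$$
So Lemma~\ref{lem:dens}~(i) shows that the sum with $M_2$ is
$$
\ll\zeta_K(1+s)^2\int_\R|\widehat w(t)|^2\,|\zeta_K(1+s+it)|^2\,dt.
$$
When $w$ has mean zero, $\widehat w(t)\ll\min\{|t|,|t|^{-1}\}$. The last
integral is then $O(1)$ by~\eqref{eq:zeta}, which proves~\eqref{eq:Q}.

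Combining \eqref{eq:deriv}, \eqref{eq:large p}, \eqref{eq:I} and~\eqref{eq:Q},
we find that
$$
-S'(s)\le\left(\frac\gamma s+\frac C{\sqrt s}\right)S(s)+Cs^{-2-r/q}
$$
for some constant $C$. Thus
$$
-\frac d{ds}\left(s^\gamma e^{2C\sqrt s}S(s)\right)\le Ce^{2C}s^{\gamma-2-r/q}.
$$
Since $\log3>1$, we have $\gamma>1+r/q$, and the right hand side is integrable
at $0$. Integration from $s$ to $s_0$ completes the proof.
\end{proof}

Let $w_0(\xi)=\xi e^{-|\xi|}$. We consider Hooley's function~\cite{Hoo2} and an
oscillating variant of it:
\begin{align*}
\Delta(k)&=\sup_{\xi\in\R}\#\{d\mid k~:~\xi<\log d\le\xi+1\},\\
\Delta^*(k)&=\sup_{\xi\in\R}\Bigl|\sum_{d\mid k}w_0(\xi-\log d)\Bigr|.
\end{align*}
The first of the next two estimates is of a standard type; see~\cite{BT2,HT}.

\begin{cor}
\label{cor:Delta}
For $Y\ge1$, we have
\begin{align}
\label{eq:Delta1}
\sum_{0<|v|\le Y}\Delta(F(v))\,\tau(F(v)^\sharp)^{2n}&\ll Y^m(\log2Y)^\eps,\\
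\label{eq:Delta2}
\sum_{0<|v|\le Y}\Delta^*(F(v))^2&\ll Y^m(\log2Y)^\eps.
\end{align}
\end{cor}

\begin{proof}
With $w(\xi)=e^{-|\xi|}$, we have $\Delta(k)\le e\|f_k\|_q$. With $w=w_0$, we
have $\Delta^*(k)\le\|f_k\|_q+\|f_k'\|_q$, and Lemma~\ref{lem:moment} applies
with $r=2$ to both $w_0$ and $w_0'$. Let $G(k)$ be either
$\Delta(k)\tau(k^\sharp)^{2n}$ or $\Delta^*(k)^2$. Taking $q$ large and
$s=1/\log y$, we get
$$
\sum_{k\le y}\mu^2(k)G(k)\varrho(k)\ll(\log y)^{1+\eps}\qquad(y\ge3).
$$
For coprime $a$ and $b$, we have $G(ab)\le\tau(a)^{2n+1}G(b)$. So
Lemma~\ref{lem:dens}~(ii) allows us to remove the factor $\mu^2(k)$, and the
result follows from Lemma~\ref{lem:NT}.
\end{proof}

The function $\Delta^*$ controls every weight of mean zero. Let $w$ be smooth
and compactly supported, with $\int_\R w=0$. Let $W$ be its compactly supported
antiderivative, and put
$$
\|w\|_*=\|W\|_1+\|w'\|_1+\|w'''\|_1.
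$$
The function $(1+|\xi|)e^{-|\xi|}/4$ has Fourier transform $(1+t^2)^{-2}$ and
derivative $-w_0/4$. Hence $w=-\frac14w_0*(W-2w'+w''')$. As $w_0$ is odd, this
gives
\begin{equation}
\label{eq:any w}
\Bigl|\sum_{d\mid k}w(\log d-\xi)\Bigr|\le\|w\|_*\,\Delta^*(k)\qquad(\xi\in\R).
\end{equation}

\subsection{The level of distribution}

After rescaling $X$, we may assume in both theorems that
$\cR\subseteq[-1,1]^m$. For $y\ge0$, let
$$
\cD_y=\{x\in X\cR\setminus\{0\}~:~|F(x)|\ge y\}.
$$
For a lattice $\Lambda\subseteq\Z^m$ of rank $m$, write
$\Lambda(Y)=\{v\in\Lambda:|v|\le Y\}$. This set includes the origin.

Let $\lambda_1\le\cdots\le\lambda_m$ be the successive minima of $\Lambda$, and
let $\cD$ be either $\cD_y$ or $[-X,X]^m$. Davenport's lemma, in the form given
by Barroero and Widmer~\cite[Theorem~1.3]{BaWi}, shows that
$$
\#(\Lambda\cap\cD)=\frac{\vol\cD}{\det\Lambda}
+O\left(\sum_{j=0}^{m-1}\frac{X^j}{\lambda_1\cdots\lambda_j}\right),
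$$
uniformly in $X$, $y$ and $\Lambda$. Taking integer combinations of vectors
that realise the first $j$ minima, we see that
$\#\Lambda(Y)\gg Y^j/(\lambda_1\cdots\lambda_j)$. Therefore
\begin{equation}
\label{eq:lattice}
\#(\Lambda\cap\cD)=\frac{\vol\cD}{\det\Lambda}
+O\left((X/Y)^{m-1}\,\#\Lambda(Y)\right)\qquad(0<Y\le X).
\end{equation}

The next lemma is a version of the level of distribution results
of~\cite{Dan,May}. We need it with a loss of only $(\log X)^\eps$.

\begin{lemma}
\label{lem:level}
For $1\le D\le X^m$, we have
\begin{multline*}
\sum_{d\le D}\sup_{y\ge0}
\Bigl|\#\{v\in\cD_y\cap\Z^m~:~d\mid F(v)\}-\varrho(d)\vol\cD_y\Bigr|\\
\ll X^{m-1}D^{1/m}(\log X)^\eps+\frac{X^m}{\log X}.
\end{multline*}
\end{lemma}

\begin{proof}
With $\mu_K$ the M\"obius function on ideals, put
$$
c_d(\fa)=\sum_{\substack{\fb\mid\fa\\ d\mid\Nm\fb}}\mu_K(\fa/\fb).
$$
This is a product of local factors $c_{p^j}(\fa_p)$, where $p^j\,\|\,d$,
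$j\ge0$, and $\fa_p$ is the $p$-part of $\fa$. A local factor is at most $2^n$
in absolute value. It vanishes unless $p^j\mid\Nm\fa_p$ and every prime occurs
in $\fa_p$ with exponent at most $j$. If $\fa_p$ is simple, it equals $1$ when
$\Nm\fa_p=p^j$ and $0$ otherwise. In particular,
\begin{equation}
\label{eq:c}
\sum_\fa|c_d(\fa)|\le\tau(d)^{2n}\mand
\sum_{\fa\mid\fA(v)}|c_d(\fa)|\le\tau(F(v)^\sharp)^{2n},
\end{equation}
and the second sum is zero unless $d\mid F(v)$.

By M\"obius inversion, $\sum_{\fa\mid\fA(v)}c_d(\fa)$ is the indicator of the
condition $d\mid F(v)$. Taking densities gives
$\varrho(d)=\sum_\fa c_d(\fa)/\det\Lambda_\fa$. So it suffices to estimate
\begin{equation}
\label{eq:errors}
\sum_{d\le D}\sum_\fa|c_d(\fa)|\,\sup_{y\ge0}
\left|\#(\Lambda_\fa\cap\cD_y)-\frac{\vol\cD_y}{\det\Lambda_\fa}\right|.
\end{equation}

Given a pair with $c_d(\fa)\ne0$, write $\fa=\fb\fc$, where $\fc$ is the product
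of the $\fa_p$ that are not simple. Then $\fb$ is simple, $d=a\,\Nm\fb$ with
$\gcd(a,\Nm\fb)=1$, and $c_d(\fa)=c_a(\fc)$. By~\eqref{eq:simple}, every
nonzero $v\in\Lambda_\fc$ satisfies $a\mid\sigma(v)$. Consequently,
$$
\frac1{\det\Lambda_\fa}=\frac1{\Nm\fb\,\det\Lambda_\fc}
\le\frac{\varrho^*(a)}{\Nm\fb}.
$$

For the pairs with $a>Z$, we estimate the two terms in~\eqref{eq:errors}
separately. The lattice points contribute $O(X^m/\log X)$, by~\eqref{eq:c} and
Lemma~\ref{lem:sing}. By Lemma~\ref{lem:dens}~(ii), the volumes contribute
$$
\ll X^m\sum_{\Nm\fb\le D}\frac1{\Nm\fb}\sum_{a>Z}\tau(a)^{2n}\varrho^*(a)
\ll X^mZ^{-\eta}\log X\le\frac{X^m}{\log X}.
$$

For the pairs with $a\le Z$, we split the range of $d$ into intervals
$(E/2,E]$ with $E=2^{-i}D\ge1$, and use~\eqref{eq:lattice} with $Y=E^{1/m}$. In
the sum of $|c_d(\fa)|\,\#\Lambda_\fa(Y)$, the origin contributes
$$
\ll\sum_{a\le Z}\tau(a)^{2n}\frac Ea\ll E(\log X)^\eps.
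$$
By~\eqref{eq:c} and~\eqref{eq:Delta1}, the other points contribute at most
$$
\sum_{0<|v|\le Y}\Delta(F(v))\,\tau(F(v)^\sharp)^{2n}\ll E(\log X)^\eps.
$$
So each interval gives $O(X^{m-1}E^{1/m}(\log X)^\eps)$, and we sum over $E$.
\end{proof}

\section{Proof of Theorem~\ref{thm:tau}}

\subsection{Cancellation among the critical divisors}

We put
$$
L=\log\log X,\qquad H=(\log X)^{1/(40m)},\qquad P=H^m,\qquad h=\log P.
$$
The following estimate is the main step in the proofs of both theorems.

\begin{prop}
\label{prop:key}
Fix $C\ge1$. Let $w$ be a smooth function supported in $[-2h-C,C]$, with
$$
\int_\R w=0,\qquad |w|\le C,\qquad \|w\|_*\le Ch^2.
$$
For $0<|v|\le X$, let $\xi_v$ be real numbers with
$C^{-1}|F(v)|^{1/2}\le e^{\xi_v}\le CX^m$. Then
\begin{equation}
\label{eq:key}
\sum_{0<|v|\le X}\Bigl|\sum_{d\mid F(v)}w(\log d-\xi_v)\Bigr|
\ll\frac{X^m(\log X)^\eps}H.
\end{equation}
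\end{prop}

We prove it in the next two subsections.

\subsection{Removing the exceptional vectors}

Let $\omega_2(k)$ be the additive function with $\omega_2(p^j)=\min\{j,2\}$.
Thus
\begin{equation}
\label{eq:omega}
\omega(d)+\omega(d')\le\omega_2(dd')
\end{equation}
for all $d$ and $d'$. We define three sets of vectors $v$ with $0<|v|\le X$:
\begin{align*}
\cE_1&=\{v~:~|F(v)|<X^n/\log X\},\\
\cE_2&=\{v~:~\sigma(v)>Z\},\\
\cE_3&=\{v~:~\omega_2(F(v))>5L/4\}.
\end{align*}

If $v\in\cE_1$, then $v_1$ is within $X(\log X)^{-1/n}$ of a complex root of
$F(t,v_2,\ldots,v_m)$. Hence $\#\cE_1\ll X^m(\log X)^{-1/n}$.
Lemma~\ref{lem:sing} gives $\#\cE_2\ll X^m/\log X$. Finally, we apply
Lemma~\ref{lem:NT} to $G(k)=z^{\omega_2(k)}$ with $z=5/4$, and get
$$
\#\cE_3\le z^{-zL}\sum_{0<|v|\le X}z^{\omega_2(F(v))}
\ll X^m(\log X)^{z-1-z\log z}\ll X^m(\log X)^{-0.028}.
$$
We have $H^2=(\log X)^{1/(20m)}$, and $1/(20m)\le0.025$. So the union $\cE$ of
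the three sets satisfies $\#\cE\ll X^m/H^2$.

By~\eqref{eq:any w}, the Cauchy--Schwarz inequality and~\eqref{eq:Delta2}, the
contribution of $\cE$ to~\eqref{eq:key} is
$$
\ll h^2(\#\cE)^{1/2}\Bigl(\sum_{0<|v|\le X}\Delta^*(F(v))^2\Bigr)^{1/2}
\ll\frac{X^m(\log X)^\eps}H.
$$

\subsection{The typical vectors}

Now let $v\notin\cE$, and suppose that $|F(v)|=dd'$ with
$w(\log d-\xi_v)\ne0$. Then $P^{-2}e^{\xi_v}\ll d\ll e^{\xi_v}$. Since
$v\notin\cE_1$ and $P^2=(\log X)^{1/20}$, both factors satisfy
$$
X^m/\log X\ll d,\,d'\ll P^2X^m.
$$
Since $v\notin\cE_3$, it follows from~\eqref{eq:omega} that one of them has at
most $5L/8$ distinct prime factors. Write that factor as $ab$, where
$a\mid\sigma(v)$ and no prime factor of $b$ is singular for $v$. Then $a\le Z$,
and by~\eqref{eq:simple} the integer $b$ is the norm of a simple ideal dividing
$\fA(v)$.

Let $\cB$ be the set of simple ideals $\fb$ with
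$$
\frac{X^m}{C'Z\log X}\le\Nm\fb\le C'P^2X^m\mand\omega(\Nm\fb)\le\frac{5L}8,
$$
where $C'$ is a large constant. There are at most
$\tau(\sigma(v))\ll(\log X)^\eps$ choices for $a$. So the vectors outside $\cE$
contribute to~\eqref{eq:key}
\begin{equation}
\label{eq:typical}
\ll(\log X)^\eps\sum_{\fb\in\cB}\#\Lambda_\fb(X).
\end{equation}

A nonnegative multiplicative function $G$ that is bounded on prime powers
satisfies
$$
\sum_{k\le y}G(k)\ll\frac y{\log y}\exp\Bigl(\sum_{p\le y}\frac{G(p)}p\Bigr);
$$
see~\cite[Theorem~01]{HT}. We take $G(k)=\nu(k)z^{\omega(k)}$, now with $z=5/8$.
For $y\ge X$, this gives
$$
\#\{\fb\in\cB~:~\Nm\fb\le y\}\ll y(\log X)^{z-1-z\log z}\ll y(\log X)^{-0.08}.
$$
As $H^{3m}=(\log X)^{0.075}$ and $P^2=H^{2m}$, we obtain
\begin{equation}
\label{eq:B}
\#\cB\ll\frac{X^m}{H^m}\mand\sum_{\fb\in\cB}\frac1{\Nm\fb}\ll\frac L{H^{3m}}.
\end{equation}

We apply~\eqref{eq:det} and~\eqref{eq:lattice} with $Y=X/H$, and separate the
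origin:
\begin{multline*}
\sum_{\fb\in\cB}\#\Lambda_\fb(X)\ll X^m\sum_{\fb\in\cB}\frac1{\Nm\fb}
+H^{m-1}\#\cB\\
+H^{m-1}\sum_{0<|v|\le X/H}\#\{\fb\in\cB~:~\fb\mid\fA(v)\}.
\end{multline*}
By~\eqref{eq:B}, the first two terms are $O(X^m/H)$. The norms of the ideals in
$\cB$ lie in $O(L)$ intervals of the form $(y,ey]$. Also, $c_{\Nm\fb}(\fb)=1$
for simple $\fb$. So~\eqref{eq:c} gives
$$
\#\{\fb\in\cB~:~\fb\mid\fA(v)\}\ll L\,\Delta(F(v))\,\tau(F(v)^\sharp)^{2n}.
$$
By~\eqref{eq:Delta1}, the third term is therefore
$$
\ll H^{m-1}(X/H)^m(\log X)^\eps=\frac{X^m(\log X)^\eps}H.
$$
In view of~\eqref{eq:typical}, this proves Proposition~\ref{prop:key}.

\subsection{Evaluation of the main term}

Fix a smooth function $\Psi$ with $\Psi(\xi)=0$ for $\xi\ge1$ and
$\Psi(\xi)+\Psi(-\xi)=1$ for all $\xi$. Pairing each divisor with its
complement, we have
$$
\tau(F(v))=2\sum_{d\mid F(v)}\Psi(\log d-\xi_v),\qquad
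\xi_v=\frac12\log|F(v)|.
$$
We write $\Psi=\Phi+w$, where
$$
\Phi(\xi)=2\Psi(\xi+h)-\Psi(\xi+2h).
$$
The function $w$ is bounded and is supported in $[-2h-1,1]$. It has mean zero,
since $\Psi(\xi)-\Psi(\xi+h)$ and $\Psi(\xi+h)-\Psi(\xi+2h)$ both have integral
$h$. Clearly $\|w\|_*\ll h^2$. So Proposition~\ref{prop:key} gives
$$
\sum_{\substack{v\in X\cR\\ v\ne0}}\tau(F(v))
=2T+O\left(\frac{X^m(\log X)^\eps}H\right),
$$
where
\begin{align*}
T&=\sum_{\substack{v\in X\cR\\ v\ne0}}\ \sum_{d\mid F(v)}\Phi(\log d-\xi_v)\\
&=-\int_\R\Phi'(t)\sum_{d\ge1}
\#\{v\in\cD_{d^2e^{-2t}}\cap\Z^m~:~d\mid F(v)\}\,dt.
\end{align*}

The function $\Phi'$ is supported in $[-2h-1,1-h]$, and $\|\Phi'\|_1\ll1$. For
$t$ in this interval, the set $\cD_{d^2e^{-2t}}$ is empty unless $d\ll X^m/P$.
Hence Lemma~\ref{lem:level} yields
$$
T=-\int_\R\Phi'(t)\int_{X\cR}\ \sum_{d\le e^t|F(x)|^{1/2}}\varrho(d)\,dx\,dt
+O\left(\frac{X^m(\log X)^\eps}H\right).
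$$
We evaluate the inner sum by Lemma~\ref{lem:dens}~(iv). Its error term
contributes
$$
\ll P^{2\eta}\int_{|x|\le X}|F(x)|^{-\eta/2}\,dx\ll P^{2\eta}X^{m-1/8}.
$$
Here the integral converges because $n\eta/2=1/8<1$, as one sees by integrating
first over $x_1$. Since $\Psi'$ is even, we have
$$
-\int_\R\Phi'(t)\,dt=1\mand-\int_\R t\,\Phi'(t)\,dt=2(-h)-(-2h)=0.
$$
Therefore
$$
2T=\int_{X\cR}\bigl(A\log|F(x)|+2B\bigr)\,dx
+O\left(\frac{X^m(\log X)^\eps}H\right).
$$
By homogeneity, the integral equals $c_1X^m\log X+c_0X^m$. Taking
$\eps=1/(200m)$ finishes the proof.

\section{Proof of Theorem~\ref{thm:box}}

Fix a smooth compactly supported function $\psi$ and put
$$
T(u)=\sum_{\substack{v\in X\cR\\ v\ne0}}\ \sum_{d\mid F(v)}
\psi(\log d-m\log X+u).
$$
Proposition~\ref{prop:key} applies with $w(\xi)=\psi(\xi)-\psi(\xi+h)$ and
$\xi_v=m\log X$. It shows that $T(0)=T(h)+o(X^m)$.

Only $d\ll X^m/P$ occur in $T(h)$. By Lemmas~\ref{lem:level}
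and~\ref{lem:dens}~(iv),
\begin{align*}
T(h)&=X^m\vol\cR\sum_{d\ge1}\varrho(d)\,\psi(\log d-m\log X+h)+o(X^m)\\
&=AX^m\vol\cR\int_\R\psi(\xi)\,d\xi+o(X^m).
\end{align*}
The number of solutions in the theorem is $T(0)$ with $\psi$ replaced by the
indicator function of $(\log\alpha,\log\beta]$. This function lies between two
smooth compactly supported functions whose integrals are arbitrarily close to
$\log(\beta/\alpha)$, and the result follows.

\section{Comments}

The equality $n=2m$ is used in an essential way for the typical vectors. It
ensures that the complementary divisor $d'$ is, like $d$, within a small power
of $\log X$ of the level of distribution. For $n>2m$ we have no control of the
prime factors of $d'$, and the method does not apply.

We have not tried to optimise the exponent $1/(50m)$. The saving comes from
large deviations of the number of prime factors, so this argument can give only
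a small power of $\log X$. It would be interesting to know whether a power
saving, as in~\cite{LePa}, holds for every $F\in\cF_m$.

\end{document}
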